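\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{The Sard Theorem for Lengths of Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\Len}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
By Sard's theorem, the lengths of the closed geodesics of a smooth Riemannian
metric form a set of measure zero. We determine how much smoothness this requires
in every dimension $n\geq3$. The conclusion holds for metrics of class $C^s$ when
$s\geq 2n-\frac52$, which is half a derivative less than Sard's theorem asks for.
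For every $2\leq s<2n-\frac52$ there are metrics on the sphere, arbitrarily
$C^s$-close to the round one, for which the lengths of simple closed geodesics
fill an interval. Above the threshold we prove the sharp bound
$(2n-2)/(s+\frac12)$ for the Hausdorff dimension of the set of lengths.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Morse \cite{Morse} and Sard \cite{Sard} says that a function with
enough derivatives has few critical values. For a function $f:\R^N\to\R$ let
$$
C_f=\{x\in\R^N \;|\; \nabla f(x)=0\}.
$$
In the H\"older scale the theorem takes the following form, due to Ku\v{c}era
\cite{Kucera}; see also \cite{Moreira}. Here $\Ha^\theta$ is the Hausdorff measure,
and $C^s=C^{k,\alpha}$ when $s=k+\alpha$, $0\leq\alpha<1$.

\begin{theorem}
\label{classical}
If $f:\R^N\to\R$ is of class $C^s$, $s\geq1$, then $\Ha^{N/s}(f(C_f))=0$.
In particular $f(C_f)$ has Lebesgue measure zero when $s\geq N$.
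\end{theorem}

Examples going back to Whitney \cite{Whitney} show that $f(C_f)$ may contain an
interval when $s<N$.

Let $g$ be a Riemannian metric of class at least $C^2$ on an $n$-dimensional
manifold $M$. Its \emph{length spectrum} $\Len(g)$ is the set of lengths of its
nonconstant closed geodesics, multiple ones included. These are the critical values
of the length functional on the space of loops. At the top of the regularity scale
the following is known, see Sou\v{c}ek \cite{Soucek} for the analytic case and
Schmidt and Sutton \cite{SS} for both statements.

\begin{theorem}
The length spectrum of a real analytic metric on a closed manifold is discrete.
Every closed manifold of dimension at least two has a $C^\infty$ metric whose length
spectrum is not discrete.
\end{theorem}

It is a standard consequence of Sard's theorem that $\Len(g)$ still has measure
zero when $g$ is of class $C^\infty$. This leads to the question that Whitney's
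examples answer for functions: \emph{how many derivatives of the metric are needed?}

The classical arguments give two bounds. Near a closed geodesic, the lengths are
critical values of a generating function of the Poincar\'e map. This function has
$2n-2$ variables and is as smooth as the metric, so $s\geq 2n-2$ is sufficient.
On the other hand, for the metric $f(q)^2dt^2+|dq|^2$ on $\Sph^1\times\R^{n-1}$, each
critical point $q$ of the positive function $f$ gives a closed geodesic of length
$2\pi f(q)$. Hence $s\geq n-1$ is necessary. This leaves open the range
$$
n-1\leq s<2n-2,
$$
which, as far as we know, has not been treated in the literature. We will show that
neither bound is the right one.

\begin{theorem}
\label{main}
Let $n\geq3$ and $s\geq 2n-\frac52$. If $g$ is a Riemannian metric of class $C^s$ on
an $n$-dimensional manifold, then
$$
\Ha^\theta(\Len(g))=0,
\qquad\text{where}\quad
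\theta=\frac{2n-2}{s+\frac12}.
$$
In particular $\Len(g)$ has Lebesgue measure zero.
\end{theorem}

Both the threshold and the exponent $\theta$ are optimal.

\begin{theorem}
\label{example}
Let $n\geq3$ and $s\geq2$. There are metrics $g$ of class $C^s$ on $\Sph^n$,
arbitrarily $C^s$-close to the round metric, with the following property.
\begin{enumerate}
\item If $s<2n-\frac52$, then for some $\eps>0$ every number in $[2\pi,2\pi+\eps]$ is
the length of a simple closed geodesic of $g$.
\item If $s\geq2n-\frac52$, then $\Len(g)$ has Hausdorff dimension $(2n-2)/(s+\frac12)$.
\end{enumerate}
Every $n$-dimensional manifold carries a $C^s$ metric with the same property.
\end{theorem}

Thus, for $n\geq3$ and $s\geq2$, \emph{all $C^s$ metrics on a given $n$-manifold have
length spectrum of measure zero if and only if $s\geq2n-\frac52$.} For instance, a $C^3$
metric on $\Sph^3$ with curvature arbitrarily close to $1$ can have an interval of
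lengths, while a $C^{3,1/2}$ metric on a $3$-manifold cannot.

On surfaces the classical argument already covers all $C^2$ metrics. Our formula
would put the threshold at $C^{1,1/2}$, where a geodesic need not be determined by
its initial velocity. We make no claim about that case.

The source of the half derivative is as follows. The generating function is obtained
by integrating along geodesics, and its derivatives of highest order turn out to be
weighted X-ray transforms of the derivatives of the metric. It is classical that
the X-ray transform gains half a derivative in $L^2$, see \cite[Chapter~II]{Natterer}
and the related averaging lemmas of \cite{GLPS}. We prove a version of this fact
for rough curves and rough weights. It places the generating function in the Besov space
$B^{s+1/2}_{2,\infty}$. The gain is obtained only in an integral norm, so we need
a Sard theorem of Sobolev type even though the hypothesis on $g$ is a H\"older condition.

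Such theorems were proved by De Pascale \cite{DePascale}, Bourgain, Korobkov and
Kristensen \cite{BKK}, Haj\l{}asz and Zimmerman \cite{HZ} and, for Bessel potential
spaces, by Ferone, Korobkov and Roviello \cite{FKR}. Our Besov space is slightly
larger than the Bessel potential space of the same order, and the difference matters
at the endpoint. We therefore include a short proof which combines two known ideas.
As in \cite{BKK}, we apply Yomdin's theorem \cite{Yomdin} to polynomial approximations
on cubes. As in \cite[Lemma~2.6]{HZ}, we gain a small factor on the cubes that are
almost filled by critical points.

The examples use thin, spherically symmetric lenses that the geodesics graze. The
delay caused by such a lens is an Abel transform of its profile. This is the
computation behind Zoll metrics of revolution \cite[Chapter~4]{Besse}. We place
$2n-2$ lenses along a great circle and let the delays add up. The idea of defeating
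Sard's theorem with a sum of Cantor-type functions of separate variables can be
found in Grinberg's note \cite{Grinberg}.

\section{Notation and auxiliary results}

This section contains the Sard theorem in Besov spaces and the averaging lemma
needed for Theorem~\ref{main}.

Manifolds are smooth, second countable and without boundary. We write $|E|$ for
Lebesgue measure and $\Ha^\theta_\infty$ for Hausdorff content, which has the same null sets
as $\Ha^\theta$. The array of partial derivatives of order $l$ is $D^lf$. The letter $C$
denotes constants that may change from line to line.

Let $s=k+\alpha$, where $k\geq0$ is an integer and $0\leq\alpha<1$. A map is of class
$C^s$ if it is of class $C^k$ and, when $\alpha>0$, its derivatives of order $k$ are locally
$\alpha$-H\"older. A \emph{family} $f_t$, $t\in[0,1]$, is of class $C^s$ if its space
derivatives of order at most $k$ are jointly continuous in $t$ and the space variable, and
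the $C^s$ norms of $f_t$ on compact sets are bounded uniformly in $t$. For $s\geq1$ these
classes are preserved by products, by compositions and by inversion of diffeomorphisms,
and the local flow of a $C^s$ family of vector fields is a $C^s$ family.

Let $f=\sum_{j\geq0}\Delta_jf$ be the Littlewood--Paley decomposition \cite{Triebel}. The
Fourier transform of $\Delta_jf$ is supported in $\{2^{j-1}\leq|\zeta|\leq2^{j+1}\}$ for
$j\geq1$, and in $\{|\zeta|\leq2\}$ for $j=0$. If $f\in C^\beta$, $\beta\geq0$, is supported
in a fixed ball, then
\begin{equation}
\label{LP}
\|D^l\Delta_jf\|_p\leq C\,2^{j(l-\beta)}\|f\|_{C^\beta}
\qquad\text{for $l\geq0$ and $1\leq p\leq\infty$.}
\end{equation}
For $\sigma>0$, the Besov space $\B^\sigma=B^\sigma_{2,\infty}(\R^N)$ consists of all $f\in L^2$
such that $\|\Delta_jf\|_2\leq C2^{-j\sigma}$. By \eqref{LP} it contains the compactly
supported functions of class $C^\beta$, $\beta\geq\sigma$. By Plancherel's theorem,
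$f\in L^2$ and $D^kf\in\B^\sigma$ imply $f\in\B^{k+\sigma}$.

We quote two facts about polynomials. The first is due to Yomdin \cite{Yomdin} (see also
\cite[Section~2]{FKR}), and the second is the Remez-type inequality of \cite{BG}.

\begin{lemma}
\label{poly}
Let $P$ be a polynomial of degree at most $m$ on $\R^N$, and let $Q$ be a cube of side $r$.
\begin{enumerate}
\item For every $e>0$, the set $\{P(x)\;|\;x\in Q,\ r|\nabla P(x)|\leq e\}$ can be covered
by $C(N,m)$ intervals of length $e$.
\item If $E\subset Q$ is measurable and $|E|\geq|Q|/2$, then $\sup_Q|P|\leq C(N,m)\sup_E|P|$.
\end{enumerate}
\end{lemma}

Denote by $\mathcal D_j$ the family of closed dyadic cubes in $\R^N$ of side $2^{-j}$.
Recall that $\B^\sigma\subset C^1$ when $\sigma>1+N/2$.

\begin{lemma}
\label{approx}
Let $f\in\B^\sigma$, $\sigma>1+N/2$, and let $m>\sigma$ be an integer. Let $j\geq0$ and
$r=2^{-j}$. There are polynomials $P_Q$, $Q\in\mathcal D_j$, of degree less than $m$ such that
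the numbers
$$
e_Q=\sup_Q\big(|f-P_Q|+r|\nabla f-\nabla P_Q|\big)
$$
satisfy $\sum_{Q\in\mathcal D_j}e_Q^2\leq Cr^{2\sigma-N}$, with $C$ independent of $j$.
\end{lemma}

\begin{proof}
Consider the norms $[h]_j=(\sum_{Q\in\mathcal D_j}\sup_Q|h|^2)^{1/2}$. Clearly $[h]_j\leq[h]_i$
for $i\geq j$. The Sobolev inequality, rescaled to each cube, gives
$$
[h]_j\leq C\,2^{jN/2}\sum_{l=0}^N2^{-jl}\|D^lh\|_2.
$$
Put $f_i=\Delta_if$. Since $\|D^lf_i\|_2\leq C_l2^{i(l-\sigma)}$, we obtain
$$
[D^lf_i]_j\leq C_l\,2^{\max(i,j)N/2}\,2^{i(l-\sigma)}.
$$
Let $P_Q$ be the Taylor polynomial of degree $m-1$ of $\sum_{i\leq j}f_i$ at the center of $Q$.
Then
$$
\Big(\sum_Qe_Q^2\Big)^{1/2}\leq Cr^m\sum_{i\leq j}[D^mf_i]_j
+\sum_{i>j}\big([f_i]_j+r[Df_i]_j\big)\leq C\,2^{j(N/2-\sigma)}.
$$
We used $m>\sigma$ in the first sum and $\sigma>1+N/2$ in the second.
\end{proof}

\begin{lemma}
\label{sard}
If $\sigma\geq N\geq3$ and $f\in\B^\sigma$, then $\Ha^{N/\sigma}(f(C_f))=0$.
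\end{lemma}

\begin{proof}
Note that $\sigma>1+N/2$. Put $\theta=N/\sigma\leq1$. It suffices to show that
$\Ha^\theta_\infty(f(K))=0$ for each compact set $K\subset C_f$.
Let $r$, $P_Q$ and $e_Q$ be as in Lemma~\ref{approx}. For every finite family
$\mathcal F\subset\mathcal D_j$, H\"older's inequality and $\theta\sigma=N$ give
\begin{equation}
\label{holder}
\sum_{Q\in\mathcal F}e_Q^\theta\leq(\#\mathcal F)^{1-\theta/2}\big(Cr^{2\sigma-N}\big)^{\theta/2}
=C\Big(\sum_{Q\in\mathcal F}|Q|\Big)^{1-\theta/2}.
\end{equation}
On $K\cap Q$ we have $r|\nabla P_Q|\leq e_Q$ and $|f-P_Q|\leq e_Q$. Hence Lemma~\ref{poly}(1) yields
\begin{equation}
\label{anycube}
\Ha^\theta_\infty(f(K\cap Q))\leq Ce_Q^\theta.
\end{equation}

Fix $0<\delta<1/2$ and call $Q$ \emph{full} if $|Q\setminus K|\leq\delta|Q|$. If $Q$ is full,
Lemma~\ref{poly}(2) shows that $r|\nabla P_Q|\leq Ce_Q$ on all of $Q$. Thus $r|\nabla f|\leq Ce_Q$
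on $Q$, while $\nabla f=0$ on $K$. Morrey's inequality with exponent $2N$ gives
\begin{equation}
\label{fullcube}
\diam f(Q)\leq Cr\Big(\frac1{|Q|}\int_{Q\setminus K}|\nabla f|^{2N}\Big)^{\frac1{2N}}
\leq C\delta^{\frac1{2N}}e_Q.
\end{equation}

Let $K_j$ be the union of the cubes of $\mathcal D_j$ that meet $K$. Those among them that are
not full have total volume at most $\delta^{-1}|K_j\setminus K|$. We apply \eqref{anycube} to
these cubes and \eqref{fullcube} to the full ones. By \eqref{holder},
$$
\Ha^\theta_\infty(f(K))\leq C\big(\delta^{-1}|K_j\setminus K|\big)^{1-\theta/2}
+C\delta^{\frac\theta{2N}}|K_j|^{1-\theta/2},
$$
where $C$ depends on neither $j$ nor $\delta$. Since $K$ is compact, $|K_j\setminus K|\to0$.
Now let $j\to\infty$ and then $\delta\to0$.
\end{proof}

The next lemma provides the extra half derivative. A dot denotes the derivative in $t$.

\begin{lemma}[Averaging lemma]
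\label{average}
Let $N=2d$, and let $t\mapsto q_t(\xi)\in\R^d$, $t\in[0,1]$, be $C^1$ curves depending on a
parameter $\xi$ in a neighborhood of $\xi_0\in\R^N$. Suppose that $(q_t,\dot q_t)$ is a family of
class $C^{5/2}$ and that $D(q_t,\dot q_t)(\xi_0)$ is invertible for every $t$.
Then every sufficiently small open ball $U$ centered at $\xi_0$ has the following property.

If $u_t$ is a family of class $C^\alpha$ on $\R^d$, $0\leq\alpha<1$, and $w_t$ is a family of class
$C^{3/2}$ supported in a fixed compact subset of $U$, then the function
$$
X(u,w)(\xi)=\int_0^1u_t(q_t(\xi))\,w_t(\xi)\,dt
$$
belongs to $\B^{\alpha+1/2}$.
\end{lemma}

\begin{proof}
For $t,t'\in[0,1]$ define
$$
\Theta_{t,t'}(\xi)=\Big(q_t(\xi),\ \int_0^1\dot q_{t+a(t'-t)}(\xi)\,da\Big).
$$
If $\Theta_{t,t'}(\xi)=(x,y)$, then $q_t(\xi)=x$ and $q_{t'}(\xi)=x+(t'-t)y$. These maps are
uniformly bounded in $C^{5/2}$ near $\xi_0$, and $\Theta_{t,t}=(q_t,\dot q_t)$. By continuity and
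compactness there is $\tau_0>0$ such that, for all small $U$,
$$
\|D\Theta_{t,t}(\xi_0)^{-1}D\Theta_{t,t'}(\xi)-\mathrm{Id}\|\leq\tfrac12
\qquad\text{when $\xi\in U$ and $|t-t'|\leq\tau_0$.}
$$
For such $t,t'$ the maps $\Theta_{t,t'}$ are therefore diffeomorphisms of $U$ onto their images,
with uniform bi-Lipschitz constants.

\noindent
{\bf Step 1.}
Let $v_t$ be a bounded continuous family with the same Fourier support condition as $\Delta_j$.
We will show that
\begin{equation}
\label{gain}
\|X(v,w)\|_2\leq C\,2^{-j/2}\sup_t\|v_t\|_\infty\,\sup_t\|w_t\|_{C^{3/2}}.
\end{equation}
We may assume that $j\geq1$ and that both suprema equal $1$. We may also replace $[0,1]$ by a
subinterval $I$ of length at most $\tau_0$. Then $\|X(v,w)\|_2^2=\int_I\int_IJ(t,t')\,dt\,dt'$, where,
after the change of variables $(x,y)=\Theta_{t,t'}(\xi)$ and with $\tau=t'-t$,
$$
J(t,t')=\iint v_t(x)\,v_{t'}(x+\tau y)\,W(x,y)\,dy\,dx,
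\qquad
W=\frac{w_t\,w_{t'}}{|\det D\Theta_{t,t'}|}\circ\Theta_{t,t'}^{-1}.
$$
The functions $W$, extended by zero, are supported in a fixed ball and are uniformly bounded in
$C^{3/2}$. In particular $|J|\leq C$.

Suppose that $2^j|\tau|\geq8$ and fix $x$. The Fourier transform of $y\mapsto v_{t'}(x+\tau y)$ is
supported in $\{2^{j-1}|\tau|\leq|\zeta|\leq2^{j+1}|\tau|\}$. Hence only the boundedly many pieces
$\Delta_iW(x,\cdot)$ with $2^i$ comparable to $2^j|\tau|$ contribute to the inner integral. By \eqref{LP},
their $L^1$ norms are at most $C(2^j|\tau|)^{-3/2}$. Thus in all cases
$$
|J(t,t')|\leq C\min\big(1,(2^j|t-t'|)^{-3/2}\big).
$$
The integral of the right hand side over $I\times I$ is at most $C2^{-j}$, which proves \eqref{gain}.

\noindent
{\bf Step 2.}
Put $\rho=\alpha+\frac12$, so $\frac12\leq\rho<\frac32$. We must show that
$\|\Delta_iX(u,w)\|_2\leq C2^{-i\rho}$ for all large $i$. Multiplying $u_t$ by a cut-off function, we
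may assume that it is supported in a fixed ball. Let $u^j=\Delta_ju$ and $\bar u=\sum_{j\leq i}u^j$.
Then $|\bar u|\leq C$, and $|D^lu^j|\leq C2^{j(l-\alpha)}$ by \eqref{LP}.

Let $\bar w$ be the convolution of $w$ with an even mollifier at scale $2^{-i}$. For large $i$ it is
supported in a fixed compact subset of $U$, and
$$
\|\bar w_t\|_{C^{3/2}}\leq C,\qquad |w-\bar w|\leq C2^{-3i/2},\qquad |D^2\bar w|\leq C2^{i/2}.
$$
Write $X(u,w)=X(\bar u,\bar w)+R$, where
$$
R=X(\bar u,w-\bar w)+\sum_{j>i}X(u^j,w).
$$
By \eqref{gain}, $\|R\|_2\leq C2^{-3i/2}+C\sum_{j>i}2^{-j\rho}\leq C2^{-i\rho}$. Next, with indices
suppressed,
\begin{align*}
D^2X(\bar u,\bar w)={}&\sum_{j\leq i}X(D^2u^j,\bar w\,Dq\,Dq)\\
&+\sum_{j\leq i}X(Du^j,2D\bar w\,Dq+\bar w\,D^2q)+X(\bar u,D^2\bar w).
\end{align*}
The weights in the first sum are bounded in $C^{3/2}$, so \eqref{gain} applies to it. We estimate
the other terms by their supremum norms. Since $2-\rho>\max(1-\alpha,\frac12)$, this gives
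$$
\|D^2X(\bar u,\bar w)\|_2\leq C\sum_{j\leq i}\big(2^{j(2-\rho)}+2^{j(1-\alpha)}\big)+C2^{i/2}
\leq C2^{i(2-\rho)}.
$$
Consequently
$\|\Delta_iX(u,w)\|_2\leq C2^{-2i}\|D^2X(\bar u,\bar w)\|_2+C\|R\|_2\leq C2^{-i\rho}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Put $d=n-1$ and $N=2d$, and write $s=k+\alpha$ as before. Since $n\geq3$, we have $s\geq\frac72$
and $k\geq3$.

Consider the set of pairs $(v,T)$, where $v$ is a unit tangent vector and $T>0$ is a period of
the geodesic with initial velocity $v$. This set is second countable. Hence it suffices to fix one
such pair $(v_0,T_0)$ and to prove that the periods $T$ of all nearby pairs form an
$\Ha^\theta$-null set. We first describe these periods as critical values of a function $S$ of $N$
variables. This part is standard. Then we show that $S$ belongs locally to $\B^{s+1/2}$ and apply
Lemma~\ref{sard}.

Let $\gamma_0$ be the closed geodesic given by $(v_0,T_0)$. Approximate it in $C^2$ by a smooth immersed
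loop, and take the normal exponential map of this loop for an auxiliary smooth metric. We obtain a
ball $B\subset\R^d$ centered at $0$, a matrix $A\in O(d)$, and a smooth local diffeomorphism
$$
E:\R\times B\to M,\qquad E(t+1,q)=E(t,Aq).
$$
The loop $\gamma_0$, and every loop $C^1$-close to it, lifts to a curve along which $dt>0$, and this
curve is the graph of a function $q(t)$ with $Aq(t+1)=q(t)$.

Let $G(t,q)$ be the inverse of the matrix of $E^*g$. It is of class $C^s$. At each point the unit
covectors $p_0\,dt+p\cdot dq$ form an ellipsoid. Those dual to vectors with $dt>0$ form its open upper
part, which is a graph $p_0=-H(t,q,p)$. Solving the quadratic equation for $p_0$ shows that
\begin{equation}
\label{ham}
H(t,q,p)=\mathsf H(G(t,q),p),
\end{equation}
where $\mathsf H$ is a smooth function on an open set. The matrix $H_{pp}$ is positive definite, because
an ellipsoid has positive curvature. Geodesics with $dt>0$, parametrized by $t$, correspond to the
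solutions of
$$
\dot z=Z_t(z),\qquad z=(q,p),\qquad Z_t=(H_p,-H_q),
$$
and their length element is $p\cdot dq-H\,dt$.

Let $z_0$ be the value at $t=0$ of the solution given by $\gamma_0$. For $z$ near $z_0$ and $0\leq t\leq1$,
let $\phi_t(z)=(q_t(z),p_t(z))$ be the solution starting from $z$. Both $Z_t$ and $\phi_t$ are families of
class $C^{s-1}$. Define
$$
\Phi(z)=(Aq_1(z),Ap_1(z)),\qquad
\ell(z)=\int_0^1\big(p_t\cdot\dot q_t-H(t,q_t,p_t)\big)\,dt.
$$
Each pair $(v,T)$ near $(v_0,T_0)$ determines a fixed point $z$ of $\Phi$ near $z_0$, and $T=\ell(z)$.
Since $A$ is orthogonal, the first variation formula reads
\begin{equation}
\label{variation}
d\ell=\Phi^*(p\cdot dq)-p\cdot dq.
\end{equation}

\begin{claim}
\label{generating}
There are linear functions $\Xi(z),Y(z)\in\R^N$ of the pair $(z,\Phi(z))$ such that $\Xi$ is a
$C^{s-1}$ diffeomorphism near $z_0$. Moreover, there is a function $S$ of class $C^s$ near
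$\xi_0=\Xi(z_0)$ such that
\begin{equation}
\label{gradS}
\nabla S\circ\Xi=Y,
\end{equation}
and every fixed point $z$ of $\Phi$ near $z_0$ satisfies $\nabla S(\Xi(z))=0$ and $S(\Xi(z))=\ell(z)$.
\end{claim}

\begin{proof}
On $\R^N\times\R^N$, with coordinates $(q,p,q',p')$, let $\lambda=p'\cdot dq'-p\cdot dq$. The diagonal
$\Lambda_0$ and the graph $\Lambda_1$ of $D\Phi(z_0)$ are Lagrangian subspaces for $d\lambda$. Choose a
Lagrangian subspace $\Lambda_2$ transverse to both. There are linear coordinates $(\xi,\eta)$ in which
$$
\Lambda_0=\{\eta=0\},\qquad\Lambda_2=\{\xi=0\},\qquad d\lambda=d(\eta\cdot d\xi).
$$
Then $\lambda-\eta\cdot d\xi=d\beta$ for a smooth function $\beta$. Both one-forms on the left restrict to
zero on $\Lambda_0$, so we may assume that $\beta=0$ on $\Lambda_0$.

Let $(\Xi(z),Y(z))$ be the coordinates $(\xi,\eta)$ of the point $(z,\Phi(z))$. Since
$\Lambda_1\cap\Lambda_2=\{0\}$, the matrix $D\Xi(z_0)$ is invertible. Define $S$ by
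$$
S(\Xi(z))=\ell(z)-\beta(z,\Phi(z)).
$$
By \eqref{variation}, $d(S\circ\Xi)=Y\cdot d\Xi$. This is \eqref{gradS}. It follows that
$\nabla S=Y\circ\Xi^{-1}\in C^{s-1}$, so $S\in C^s$. If $\Phi(z)=z$, then $(z,\Phi(z))\in\Lambda_0$, where both
$\eta$ and $\beta$ vanish. This proves the last assertion.
\end{proof}

Call a function defined near $z_0$ \emph{admissible} if it is the sum of a function of class
$C^{1+\alpha}$ and finitely many integrals
\begin{equation}
\label{adm}
\int_0^1u_t(q_t(z))\,w_t(z)\,dt,
\end{equation}
where $u_t$ is a family of class $C^\alpha$ on $\R^d$ and $w_t$ is a family of class $C^{s-2}$.
Since $k\geq3$, we have $s-2\geq1+\alpha$. Hence the product of an admissible function and a function
of class $C^{s-2}$ is admissible.

\begin{claim}
\label{top}
The components of $D^kS\circ\Xi$ are admissible.
\end{claim}

\begin{proof}
Put $m=k-1\geq2$. We begin with the components of $D^m\phi_1$.

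By \eqref{ham}, $H_p=\mathsf H_p(G,p)$ and $H_q=\mathsf H_G(G,p)\,\partial_qG$. Thus derivatives of $G$ of order
$k$ enter $D^mZ_t$ only linearly, and $D^mZ_t$ is a finite sum
\begin{equation}
\label{DmZ}
D^mZ_t(q,p)=\sum_\nu u_{\nu,t}(q)\,a_\nu(G(t,q),p)+R_t(q,p).
\end{equation}
Here the $u_{\nu,t}$ are the $q$-derivatives of order $k$ of the entries of $G(t,\cdot)$, and the $a_\nu$
are smooth. The remainder $R_t$ is a smooth function of $p$ and of the $q$-derivatives of $G$ of order
at most $k-1$. Hence the families $u_{\nu,t}$ are of class $C^\alpha$, and $R_t$ is of class $C^{1+\alpha}$.
The curves $q_t(z)$ stay in a compact subset of $B$, so with a cut-off function we may regard the
$u_{\nu,t}$ as defined on $\R^d$. The essential point is that they do not depend on $p$.

Differentiating $\dot\phi_t=Z_t\circ\phi_t$ $m$ times in $z$ gives
$$
\frac d{dt}D^m\phi_t=(DZ_t\circ\phi_t)D^m\phi_t+(D^mZ_t\circ\phi_t)(D\phi_t,\dots,D\phi_t)+R'_t.
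$$
The term $R'_t$ is a polynomial in $D^iZ_t\circ\phi_t$ and $D^i\phi_t$ with $1\leq i\leq m-1$, so it is a
family of class $C^{s-1-(m-1)}=C^{1+\alpha}$. The homogeneous equation has the fundamental matrix
$D\phi_t$, and $D^m\phi_0=0$ because $m\geq2$. Therefore
$$
D^m\phi_1=\int_0^1D\phi_1(D\phi_t)^{-1}\Big[(D^mZ_t\circ\phi_t)(D\phi_t,\dots,D\phi_t)+R'_t\Big]\,dt.
$$
The families $D\phi_t$ and $(D\phi_t)^{-1}$ are of class $C^{s-2}$. When we insert \eqref{DmZ}, the terms
containing $u_{\nu,t}$ take the form \eqref{adm}, and the other terms are of class $C^{1+\alpha}$. So the
components of $D^m\phi_1$ are admissible. Since $\Xi$ and $Y$ are linear in $(z,\phi_1(z))$ and $m\geq2$, the
same is true of $D^m\Xi$ and $D^mY$.

Now differentiate \eqref{gradS} $m$ times:
$$
\big((D^m\nabla S)\circ\Xi\big)(D\Xi,\dots,D\Xi)=D^mY-(D^2S\circ\Xi)\,D^m\Xi+R''.
$$
Here $R''$ is a polynomial in $D^iS\circ\Xi$, $i\leq k-1$, and in $D^i\Xi$, $i\leq m-1$, so it is of class
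$C^{1+\alpha}$. Also $D^2S\circ\Xi\in C^{s-2}$. Hence the right hand side has admissible components. As
$(D\Xi)^{-1}\in C^{s-2}$, the claim follows.
\end{proof}

\begin{claim}
\label{besov}
There is $\chi\in C_c^\infty(\R^N)$, equal to $1$ near $\xi_0$, such that $\chi S\in\B^{s+1/2}$.
\end{claim}

\begin{proof}
Let $\tilde q_t=q_t\circ\Xi^{-1}$. The map $(\tilde q_t,\dot{\tilde q}_t)$ is the composition of
$\phi_t\circ\Xi^{-1}$ with $(q,p)\mapsto(q,H_p(t,q,p))$. Its differential is invertible because $H_{pp}$ is.
It is a family of class $C^{s-1}$, and $s-1\geq\frac52$. Hence Lemma~\ref{average} applies to the curves
$\tilde q_t$. Choose $\chi$ supported in a sufficiently small ball $U$ given by that lemma.

The difference $D^k(\chi S)-\chi D^kS$ involves derivatives of $S$ of order at most $k-1$, so it is of class
$C^{1+\alpha}$. By Claim~\ref{top}, each component of $D^k(\chi S)$ is therefore the sum of a compactly
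supported function of class $C^{1+\alpha}$ and finitely many functions
$$
\int_0^1u_t(\tilde q_t(\xi))\,\chi(\xi)\,w_t(\Xi^{-1}(\xi))\,dt.
$$
The weights are of class $C^{s-2}$, and $s-2\geq\frac32$. By Lemma~\ref{average} and \eqref{LP},
$D^k(\chi S)\in\B^{\alpha+1/2}$. Thus $\chi S\in\B^{k+\alpha+1/2}$.
\end{proof}

We can now finish the proof. By Claim~\ref{generating}, the periods of all pairs close enough to
$(v_0,T_0)$ are critical values of $\chi S$. By Claim~\ref{besov}, $\chi S\in\B^\sigma$ with
$\sigma=s+\frac12\geq2n-2=N\geq4$. Lemma~\ref{sard} shows that these periods form an
$\Ha^{N/\sigma}$-null set, and $N/\sigma=\theta\leq1$. The proof of Theorem~\ref{main} is complete. \qed

\section{Proof of Theorem~\ref{example}}

We keep the notation $d=n-1$, $N=2d$, and denote the round metric by $g_0$. Fix $s\geq2$ and
$$
0<\mu<2^{-s-1/2}.
$$
We first construct the profile of a lens, then compute its effect on a geodesic, and finally
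combine $N$ lenses.

\begin{lemma}
\label{profile}
For every $\eta>0$ there are a set $K\subset[\frac12,\frac12+\eta]$ and a function $\kappa\in C^{s-1}(\R)$,
vanishing on $[\frac12+2\eta,\infty)$, such that
$$
F(y)=\int_y^\infty\kappa(x)\sqrt{x-y}\,dx
$$
satisfies
$$
F'=0\ \text{ on }K
\qquad\text{and}\qquad
F(K)=\Big\{\sum_{i=1}^\infty a_i\mu^i\;\Big|\;a_i\in\{0,1\}\Big\}.
$$
\end{lemma}

\begin{proof}
It suffices to do this with $K\subset[0,1]$ and $\kappa=0$ on $[2,\infty)$. Indeed, we can then replace
$K$ by $\frac12+\eta K$ and $\kappa$ by $\eta^{-3/2}\kappa((x-\frac12)/\eta)$.

Choose $0<\lambda<\frac12$ with $\mu<\lambda^{s+1/2}$. Let $K$ be the Cantor set of the points
$$
y(a)=(1-\lambda)\sum_{i=1}^\infty a_i\lambda^{i-1},\qquad a_i\in\{0,1\}.
$$
The digits $a_1,\dots,a_i$ determine an interval $I=[y_I,y_I+\lambda^i]$ of generation $i$ that contains
$y(a)$. Two such intervals are at distance at least $(1-2\lambda)\lambda^i$. Let $\varphi$ be smooth, equal to
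$1$ on $[0,1]$, and supported in $(\lambda-\frac12,\frac32-\lambda)$. Put
$$
F_i(y)=\mu^i\sum_I\varphi\big(\lambda^{-i}(y-y_I)\big),
$$
where the sum is over the intervals of generation $i$ with $a_i=1$. The summands have disjoint supports
in $(-1,2)$, and
$$
F_i(y(a))=a_i\mu^i,\qquad F_i'(y(a))=0,\qquad |F_i^{(l)}|\leq C_l\,\mu^i\lambda^{-il}.
$$
Define
$$
\kappa_i(x)=\frac2\pi\int_0^\infty F_i''(x+t)\,\frac{dt}{\sqrt t}.
$$
This is a smooth function that vanishes on $[2,\infty)$. Since
$\int_y^z\sqrt{(x-y)/(z-x)}\,dx=\frac\pi2(z-y)$, Fubini's theorem gives Abel's inversion formula
$$
\int_y^\infty\kappa_i(x)\sqrt{x-y}\,dx=\int_y^\infty F_i''(z)(z-y)\,dz=F_i(y).
$$
To estimate $\kappa_i^{(l)}$, split the integral at $t=\lambda^i$ and integrate by parts once on
$[\lambda^i,\infty)$. We get
$$
|\kappa_i^{(l)}|\leq2\lambda^{i/2}\|F_i^{(l+2)}\|_\infty+2\lambda^{-i/2}\|F_i^{(l+1)}\|_\infty
\leq C_l\,\mu^i\lambda^{-i(l+3/2)}.
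$$
Interpolating between consecutive integers $l$ yields
$\|\kappa_i\|_{C^{s-1}}\leq C(\mu\lambda^{-s-1/2})^i$. Hence $\kappa=\sum_i\kappa_i$ converges in $C^{s-1}$, and
$F=\sum_iF_i$. The last series converges in $C^1$ because $\mu<\lambda$, so $F$ has the required properties.
\end{proof}

Let $0<\eta<\frac1{20}$, and define $R\in(\frac\pi4,\frac\pi3)$ by $\sin^2R=\frac12+3\eta$. With $\kappa$ from
Lemma~\ref{profile} and $\eps>0$, put
$$
h(r)=\eps\sin^2r\,\cos r\;\kappa(\sin^2r),\qquad
\psi(r)=r-\int_r^Rh,\qquad r\in[\tfrac\pi8,\tfrac{3\pi}8].
$$
For small $\eps$, the function $\psi$ is a $C^s$ diffeomorphism onto an interval containing
$[\frac\pi6,\frac\pi3]$. Given $c\in\Sph^n$, let $(\rho,\omega)\in(0,\pi)\times\Sph^{n-1}$ be polar coordinates
centered at $c$, so that $g_0=d\rho^2+\sin^2\rho\,d\omega^2$. The \emph{lens} with center $c$ is the metric
$$
g_{c,\eps}=d\rho^2+f(\rho)^2d\omega^2,\qquad f=\sin\circ\,\psi^{-1},
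$$
on the shell $\{\frac\pi6<\rho<\frac\pi3\}$. It is of class $C^s$, and it equals $g_0$ in a neighborhood of
$\{\rho\geq R\}$. The maps $\psi^{-1}$ stay bounded in $C^s$ as $\eps\to0$, so the function
$\psi^{-1}(\rho)-\rho=\int_{\psi^{-1}(\rho)}^Rh$ has $C^s$ norm $O(\eps)$. Hence $g_{c,\eps}\to g_0$ in $C^s$.

\begin{claim}
\label{lens}
Let $\Gamma$ be a great circle with $y=\sin^2\dist(c,\Gamma)\in K$, and let $\eps$ be small. Consider the
geodesic of $g_{c,\eps}$ that enters $\{\rho\leq R\}$ at the same point and with the same unit velocity as
$\Gamma$. It leaves this set at the same point and with the same velocity as $\Gamma$, and its arc in this
set is longer than that of $\Gamma$ by $\eps F(y)$.
\end{claim}

\begin{proof}
Along a geodesic of a warped product, $\omega$ moves on a great circle of $\Sph^{n-1}$ determined by the
initial velocity, and $f^2|\dot\omega|$ is constant. Since the metrics agree near $\rho=R$, the great circle
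and the constant are the same as for $\Gamma$. The constant equals $\sqrt y$. Thus
$$
\dot\rho^2=1-y/f^2,\qquad|\dot\omega|=\sqrt y/f^2.
$$
As $f'>0$, the coordinate $\rho$ decreases until $f=\sqrt y$ and then increases back to $R$. Put
$b=\arcsin\sqrt y$ and substitute $\rho=\psi(r)$, $d\rho=(1+h)\,dr$. The length of the arc and the angle
traversed by $\omega$ are, respectively,
$$
2\int_b^R\frac{(1+h(r))\sin r}{\sqrt{\sin^2r-y}}\,dr
\qquad\text{and}\qquad
2\int_b^R\frac{(1+h(r))\sqrt y}{\sin r\sqrt{\sin^2r-y}}\,dr.
$$
For $h=0$ these are the values for $\Gamma$. The substitution $x=\sin^2r$ shows that the increase in length is
$$
\eps\int_y^\infty\frac{x\,\kappa(x)}{\sqrt{x-y}}\,dx=\eps\big(F(y)-2yF'(y)\big),
$$
and the increase in angle is
$$
\eps\sqrt y\int_y^\infty\frac{\kappa(x)}{\sqrt{x-y}}\,dx=-2\eps\sqrt y\,F'(y).
$$
Since $F'(y)=0$, the exit point is unchanged and the length increases by $\eps F(y)$. The exit velocity is
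then determined by the formulas for $\dot\rho$ and $\dot\omega$, so it is unchanged too.
\end{proof}

Now let
$$
D_\mu=\Big\{\sum_{i=1}^\infty b_i\mu^i\;\Big|\;b_i\in\{0,1,\dots,2^N-1\}\Big\}.
$$

\begin{claim}
\label{combine}
Let $W$ be an open neighborhood of a great circle. There are metrics $g$, arbitrarily $C^s$-close to $g_0$
and equal to $g_0$ outside a compact subset of $W$, such that for some $\eps>0$ every number in
$2\pi+\eps D_\mu$ is the length of a simple closed geodesic of $g$ contained in $W$.
\end{claim}

\begin{proof}
Write $\Sph^n\subset\R^2\times\R^d$ so that the great circle is $\gamma_0(t)=(\cos t,\sin t)\in\R^2$. Choose
$0<t_1<\dots<t_N<\pi$ and put $x_j=\gamma_0(t_j)$. Let $e_1,\dots,e_d$ be the standard basis of $\R^d$, and
set $e_{j+d}=e_j$. The centers of the lenses will be
$$
c_j=\frac{x_j+e_j}{\sqrt2},\qquad j=1,\dots,N.
$$
The distance from $c_j$ to $\gamma_0$ is $\frac\pi4$, and it is attained only at $x_j$.

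Great circles near $\gamma_0$ are the intersections of $\Sph^n$ with the graphs of small linear maps
$L:\R^2\to\R^d$. For such a circle $\Gamma$, the number $y_j=\sin^2\dist(c_j,\Gamma)$ is the squared Euclidean
distance from $c_j$ to the graph of $L$. It is a smooth function of $L$, and
$$
y_j=\tfrac12|e_j-Lx_j|^2+O(|L|^2)=\tfrac12-\langle e_j,Lx_j\rangle+O(|L|^2).
$$
For $j\leq d$, the vectors $x_j$ and $x_{j+d}$ form a basis of $\R^2$. Hence the $N$ linear forms
$L\mapsto\langle e_j,Lx_j\rangle$ are independent. By the inverse function theorem, $y=(y_1,\dots,y_N)$ is a
system of coordinates on the great circles near $\gamma_0$, and $\gamma_0$ has coordinates
$(\frac12,\dots,\frac12)$. Denote the circle with coordinates $y$ by $\Gamma_y$.

Choose $0<\delta<\frac\pi{36}$ so that the round balls $B(x_j,3\delta)$ are disjoint and contained in $W$.
Then $B(x_j,3\delta)$ lies in the shell around $c_j$. Next choose $\eta$ so small that, for all
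$y\in[\frac12,\frac12+\eta]^N$, the circle $\Gamma_y$ is defined and lies in $W$, and the arcs
$$
\Gamma_{y,j}=\{x\in\Gamma_y\;|\;\dist(x,c_j)\leq R\}
$$
lie in $B(x_j,\delta)$. This is possible because these arcs shrink to $x_j$ as $\eta\to0$. We fix this $\eta$
and the corresponding $K$, $\kappa$ and $F$.

Let $\chi_j\in C_c^\infty(B(x_j,3\delta))$ take values in $[0,1]$ and equal $1$ on $B(x_j,2\delta)$. Put
$\eps_j=2^{j-1}\eps$ and
$$
g=g_0+\sum_{j=1}^N\chi_j\,(g_{c_j,\eps_j}-g_0).
$$
Then $g\to g_0$ in $C^s$ as $\eps\to0$.

Let $y\in K^N$. Replace each arc $\Gamma_{y,j}$ of $\Gamma_y$ by the geodesic arc of $g_{c_j,\eps_j}$ from
Claim~\ref{lens}. As $\eps\to0$, the lenses converge to $g_0$ in $C^2$ and the changes in length tend to zero.
Hence the new arcs converge to the old ones in $C^1$, uniformly in $y$. For small $\eps$, the $j$th new arc
therefore lies in $B(x_j,2\delta)$, where $g=g_{c_j,\eps_j}$. The rest of $\Gamma_y$ is at distance at least $R$
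from every $c_j$, so $g=g_0$ near it. By Claim~\ref{lens}, positions and velocities match at the junctions.

Thus the modified curve is a closed geodesic of $g$ contained in $W$. It is simple because it is $C^1$-close
to a great circle. Its length is
$$
2\pi+\eps\sum_{j=1}^N2^{j-1}F(y_j).
$$
By Lemma~\ref{profile}, we can prescribe $F(y_j)=\sum_ia_{i,j}\mu^i$ with arbitrary $a_{i,j}\in\{0,1\}$. Then
$b_i=\sum_j2^{j-1}a_{i,j}$ is an arbitrary sequence in $\{0,\dots,2^N-1\}$, and the claim follows.
\end{proof}

It remains to choose $\mu$.

\noindent
{\bf Case:} $s<2n-\frac52$.

Here $s+\frac12<N$, so we may take $\mu=2^{-N}$. Then $D_\mu=[0,1]$, and Claim~\ref{combine} gives
assertion (1).

\noindent
{\bf Case:} $s\geq2n-\frac52$.

Now every allowed $\mu$ is less than $2^{-N}$, so $D_\mu\subset[0,1)$. Hence $D_\mu$ is the disjoint union of the
$2^N$ sets $\mu(b+D_\mu)$, $0\leq b<2^N$. This self-similar set has Hausdorff dimension
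$N\log2/\log(1/\mu)$, which tends to $N/(s+\frac12)$ as $\mu\to2^{-s-1/2}$.

Take a sequence $\mu_\nu$ increasing to $2^{-s-1/2}$. Since $d\geq2$, there is a linear isometric embedding
$L:\R^2\to\R^d$. The graph of $2^{-\nu}L$ cuts out a great circle at constant distance $\arctan2^{-\nu}$ from
$\gamma_0$. These circles, $\nu\geq1$, have pairwise disjoint neighborhoods $W_\nu$. Apply Claim~\ref{combine} in
$W_\nu$ with $\mu=\mu_\nu$, choosing perturbations whose $C^s$ norms have an arbitrarily small sum. Adding all
of them to $g_0$ gives a $C^s$ metric $g$ such that $\Len(g)$ contains a similar copy of every $D_{\mu_\nu}$.
So $\Len(g)$ has dimension at least $N/(s+\frac12)$, and equality holds by Theorem~\ref{main}. This is
assertion (2).

In both cases we may arrange that all the closed geodesics constructed lie within distance $\frac\pi4$ of
$\gamma_0$. The tube of radius $\frac\pi3$ about $\gamma_0$ is diffeomorphic to $\Sph^1\times\R^{n-1}$, so it embeds
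in every $n$-manifold $M$. With a partition of unity we obtain a $C^s$ metric on $M$ that agrees with $g$ near
the closed tube of radius $\frac\pi4$. All the closed geodesics above survive, and Theorem~\ref{main} again gives
the upper bound in (2). The proof of Theorem~\ref{example} is complete. \qed

\begin{thebibliography}{99}

\bibitem{Besse}
A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{BKK}
J. Bourgain, M. V. Korobkov, J. Kristensen, On the Morse--Sard property and level sets of $W^{n,1}$
Sobolev functions on $\R^n$, \emph{J. Reine Angew. Math.} 700 (2015), 93--112.

\bibitem{BG}
Yu. A. Brudnyi, M. I. Ganzburg, On an extremal problem for polynomials in $n$ variables,
\emph{Math. USSR Izv.} 7 (1973), 345--356.

\bibitem{DePascale}
L. De Pascale, The Morse--Sard theorem in Sobolev spaces, \emph{Indiana Univ. Math. J.} 50 (2001), 1371--1386.

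\bibitem{FKR}
A. Ferone, M. V. Korobkov, A. Roviello, On some universal Morse--Sard type theorem, arXiv:1706.05266.

\bibitem{GLPS}
F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport
equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{Grinberg}
E. L. Grinberg, On the smoothness hypothesis in Sard's theorem, \emph{Amer. Math. Monthly} 92 (1985), 733--734.

\bibitem{HZ}
P. Haj\l{}asz, S. Zimmerman, The Dubovitski\u{\i}--Sard theorem in Sobolev spaces, arXiv:1506.00025.

\bibitem{Kucera}
M. Ku\v{c}era, Hausdorff measures of the set of critical values of functions of the class $C^{k,\lambda}$,
\emph{Comment. Math. Univ. Carolin.} 13 (1972), 333--350.

\bibitem{Moreira}
C. G. Moreira, Hausdorff measures and the Morse--Sard theorem, \emph{Publ. Mat.} 45 (2001), 149--162.

\bibitem{Morse}
A. P. Morse, The behavior of a function on its critical set, \emph{Ann. of Math.} 40 (1939), 62--70.

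\bibitem{Natterer}
F. Natterer, \emph{The mathematics of computerized tomography}, Teubner and Wiley, 1986.

\bibitem{Sard}
A. Sard, The measure of the critical values of differentiable maps, \emph{Bull. Amer. Math. Soc.} 48 (1942), 883--890.

\bibitem{SS}
B. Schmidt, C. J. Sutton, Two remarks on the length spectrum of a Riemannian manifold,
\emph{Proc. Amer. Math. Soc.} 139 (2011), 4113--4119.

\bibitem{Soucek}
J. Sou\v{c}ek, Morse--Sard theorem for closed geodesics, \emph{Comment. Math. Univ. Carolin.} 25 (1984), 265--272.

\bibitem{Triebel}
H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.

\bibitem{Whitney}
H. Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935), 514--517.

\bibitem{Yomdin}
Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings,
\emph{Math. Ann.} 264 (1983), 495--515.

\end{thebibliography}

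\end{document}
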